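\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[The inverse spectral problem for conformal tori]{The inverse spectral problem for conformal $2$--tori in the $4$--sphere}
\author{Claude}
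\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A class of surfaces is well understood once its members can be built from simpler data. For minimal surfaces such data are the holomorphic functions in the Weierstrass formula. For tori of constant mean curvature \cite{PS,Hi} and for Willmore tori \cite{Sch,Bo} they are a compact Riemann surface, the spectral curve, and a point in its Jacobian. In these examples an elliptic equation keeps the genus of the curve finite.

The curve itself exists without any equation. Taimanov \cite{Ta} and Grinevich and Schmidt \cite{GS} attached one to every torus in $\R^3$. Bohle, Leschke, Pedit and Pinkall \cite{BLPP} attached one to every conformal immersion $f\colon T^2\to S^4$ with trivial normal bundle. It is the normalization $\Sigma$ of the spectrum $S\subset\Hom(\pi_1T^2,\C_*)$, which consists of the monodromies of solutions of a Dirac equation. The points of $\Sigma$ are Darboux transforms of $f$, and these transforms have the same spectrum as $f$. This led the authors of \cite{BLPP} to view the space of all conformal tori as a completely integrable system. The curve should be the conserved quantity, and the tori with a given curve should form an abelian group generated by Darboux transformations.

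The Willmore and Lawson conjectures, which motivated much of this theory, have since been proved by other methods \cite{MN,Br,NW}. The description of the space of conformal tori has remained incomplete. It calls for a solution of the inverse spectral problem: one has to say which curves occur, which further data determine the torus, and what the set of tori with a given curve looks like.

For Hill's operator these questions were answered by Marchenko and Ostrovskii \cite{MO} and by McKean and Trubowitz \cite{MT}. The theory in two variables begins with Dubrovin, Krichever and Novikov \cite{DKN}. It was carried to infinite genus, for heat and Schr\"odinger operators, by Krichever \cite{Kr} and by Feldman, Kn\"orrer and Trubowitz \cite{FKT}. For conformal tori the reconstruction has been studied in finite genus \cite{BLPP,BPP,McI,Sch}. In particular, Schmidt \cite{Sch} identified a fourfold point of the spectrum as the condition for the surface to close up. His converse, in finite genus, allows line bundles of non--zero degree, which amount to singular potentials, and it allows branch points. So besides infinite genus there is a second difficulty. The curve has no real ovals and may be singular, and a real point of its Jacobian need not give a smooth immersion.

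In this paper we solve the inverse problem for smooth tori of arbitrary spectral genus. Far out, a spectrum consists of two planes joined along a lattice by handles whose sizes decay rapidly. We call a curve of this shape \emph{asymptotically free} if, in addition, it is invariant under conjugation and its real points are isolated. Our first result classifies all conformal immersions with trivial normal bundle, up to M\"obius transformations, by quaternionic sheaves on such curves (Theorems~\ref{t:bundles} and~\ref{t:tori}). Nothing is assumed about the genus, the singularities or the energy.

The second result determines the curves. An irreducible curve is the spectrum of a conformal immersion if and only if a translate of it by a positive real representation is asymptotically free and it has multiplicity at least four at the trivial representation (Theorem~\ref{t:curves}). Every spectrum of infinite genus is irreducible.

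The third result describes the level sets. Suppose that the spectrum is irreducible and has only real nodes and one ordinary fourfold point. Then the tori with this spectrum form an open dense subset of a compact torus $(S^1)^g$, where $g\le\infty$ is the spectral genus, and Darboux transformations act by translations. If the Willmore energy is less than $8\pi$, then the whole torus is filled. In that case two tori have the same spectrum exactly when one is a limit of iterated Darboux transforms of the other. This is the picture proposed in \cite{BLPP}. For worse singularities the same holds for a distinguished part of the level set (Theorem~\ref{t:iso}).

Our method is to cut the distant handles and cap them with discs. The result is a compact curve, and the handles survive as a compact perturbation of its $\dbar$--operator. Riemann--Roch arguments then apply, and no theta functions are needed. Several ingredients are borrowed. The Fourier reduction in Section~2 follows \cite{Kr,FKT,Sch,BPP}, the construction of the potential is Krichever's Baker--Akhiezer scheme, and the kernel in Section~3.3 is that of Grinevich and Orlov \cite{GO}. Singular potentials and branch points are avoided by a codimension estimate modelled on Martens' theorem in Brill--Noether theory \cite{ACGH}. We do not treat non--trivial normal bundles, and we do not single out the tori that lie in $S^3$.

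\section{The spectral data}

We introduce the objects that will classify conformal tori and show that every torus gives rise to them. Standard facts on families of operators and on curves are collected in the appendix.

\subsection{Conformal tori and Dirac operators}
A conformal immersion $f\colon T^2=\C/\Gamma\to S^4=\mathbb{HP}^1$ is a line subbundle $L$ of the trivial $\mathbb H^2$--bundle $V$. The quotient $W=V/L$ is a quaternionic holomorphic line bundle, and the constant sections span a $2$--dimensional linear system $H\subset H^0(W)$. The pair $(W,H)$ determines $f$ up to M\"obius transformations, by which we always mean orientation preserving ones. A pair comes from an immersion if and only if no non--zero section in $H$ vanishes to second order anywhere. The normal bundle has degree $2\deg W$. For all this see \cite{FLPP} and \cite[Section 2.1]{BLPP}. From now on $\deg W=0$.

Let $\Lambda$ be the lattice of all $\kappa$ for which $\chi_\kappa(z)=e^{\kappa z-\bar\kappa\bar z}$ is $\Gamma$--periodic. We write the points of $X=\Hom(\Gamma,\C_*)$ as $h_\gamma=e^{a\gamma+b\bar\gamma}$, where $(a,b)$ is determined up to adding $(\kappa,-\bar\kappa)$. Conjugation is $\rho(a,b)=(\bar b,\bar a)$, and $u=a+\bar b$ is a proper function on $X$. For a function $g$ we put $g^*=\overline{g\circ\rho}$.

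The complex line bundle underlying $W$ is the flat bundle of a positive real representation $h_0$. We fix one such $h_0$ for each holomorphic isomorphism class. Sections of $W$ are then maps $\psi\colon\C\to\C^2$ with monodromy $h_0$, the quaternionic structure is $\psi j=(-\bar\psi_2,\bar\psi_1)$, and the holomorphic structure is
\begin{equation}\label{e:D}
D=\begin{pmatrix}\dbar&-\bar q\\ q&\partial\end{pmatrix},\qquad \partial=\frac{\partial}{\partial z}.
\end{equation}
The potential $q$ is smooth and periodic, and it is unique up to a constant factor of modulus one. The Willmore energy is $\W=4\int_{T^2}|q|^2$. Let $S(q)\subset X$ be the set of monodromies of non--zero solutions of $D\psi=0$. The spectrum of $W$ is $h_0^{-1}S(q)$. We work with $S(q)$, so that $h_0$ plays the role of the trivial representation.

\subsection{Asymptotically free curves}
Let $20\epsilon$ be the length of a shortest vector of $\Lambda$. The bidiscs $B_\kappa=\{|a-\kappa|<4\epsilon,\ |b|<4\epsilon\}\subset X$ are $\rho$--invariant, and on $B_\kappa$ we have $b^*=a-\kappa$. A quantity is called \emph{negligible} if it is $O(|\kappa|^{-N})$ for every $N$.

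\begin{definition}
A reduced analytic curve $S\subset X$ is \emph{asymptotically free} if it is $\rho$--invariant, its real points are isolated, and outside a compact set it is the union of the following pieces:
\begin{enumerate}
\item the graph $U$ of a holomorphic function $b=O(1/|a|)$, defined for large $a$ with $\operatorname{dist}(a,\Lambda)>\epsilon$, and its conjugate $\rho U$;
\item the curves $S\cap B_\kappa=\{\xi\eta=-t_\kappa\}$, where $\xi=a-\kappa+O(1/|\kappa|)$ is holomorphic on $B_\kappa$, $\eta=\xi^*$, and the constants $t_\kappa\ge0$ are negligible.
\end{enumerate}
\end{definition}

Let $\pi\colon\Sigma\to S$ be the normalization. Since the real points are isolated, $\rho$ has no fixed points on $\Sigma$. The \emph{handle} $Y_\kappa\subset\Sigma$ is the part over $\{|\xi|,|\eta|<3\epsilon\}$. It is an annulus if $t_\kappa>0$ and a pair of discs if $t_\kappa=0$. As $X$ contains no compact curves, each component of $\Sigma$ contains $U$ or $\rho U$. In particular $S$ is irreducible if $\Sigma$ has infinite genus.

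\begin{definition}
\emph{Spectral data} on an asymptotically free curve $S$ consist of
\begin{enumerate}
\item a holomorphic line bundle $\cL\to\Sigma$ with an antiholomorphic, fiberwise antilinear lift $j$ of $\rho$ such that $j^2=-1$;
\item a $j$--invariant $\cO_X$--submodule $\cE\subset\pi_*\cL$ of finite total colength which generates $\cL$;
\item a holomorphic frame $e$ of $\cL$ over $U$.
\end{enumerate}
We require that for large $\kappa$, and for some choice of the coordinates $\xi$, the bundle $\cL|_{Y_\kappa}$ is generated by sections $e_+$ and $e_-=je_+$ such that
\begin{equation}\label{e:rel}
\xi e_-=c_\kappa e_+,\qquad \eta e_+=-\bar c_\kappa e_-,\qquad |c_\kappa|^2=t_\kappa
\end{equation}
with constants $c_\kappa$, and such that $e_+/e-1$ is negligible on $Y_\kappa\cap U$.

An \emph{isomorphism} of data on $S$ is a bundle isomorphism which preserves $j$ and $\cE$ and under which the ratio of the frames $e$ is bounded above and below. The data are \emph{normal} if $\cE=\pi_*\cL$.
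\end{definition}

By Laurent expansion, every section of $\cL$ over $Y_\kappa$ is uniquely of the form
\begin{equation}\label{e:split}
f_+(\xi)e_++f_-(\eta)e_-
\end{equation}
with $f_\pm$ holomorphic on the disc of radius $3\epsilon$.

\subsection{The spectral data of a holomorphic line bundle}
The solutions of $D\psi=0$ with monodromy $h$ form the kernel bundle over the normalization of $S(q)$, see \cite[Section 3.3]{BLPP} and \cite{BPP}. Let $\cL(q)$ be its dual. Evaluation of solutions at $z$ gives sections $\psi_1(z),\psi_2(z)$ of $\cL(q)$, which generate an $\cO_X$--module $\cE(q)\subset\pi_*\cL(q)$. The quaternionic structure induces a lift $j$ with $j\psi_1=\psi_2$ and $j\psi_2=-\psi_1$. We write $\langle\,\cdot\,\rangle$ for the mean over $T^2$, and for periodic $\phi$ we put $\|\phi\|_N=\sum_{\mu\in\Lambda}(1+|\mu|)^N|\hat\phi(\mu)|$.

\begin{lemma}\label{l:direct}
The curve $S(q)$ is asymptotically free. Together with $e=\langle e^{-az-b\bar z}\psi_1\rangle$, the objects above are spectral data on it. On $U$ we have
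\begin{equation}\label{e:asym}
\psi=e^{az+b\bar z}\big((1,0)+O(1/|a|)\big)e
\end{equation}
in the norm $\|\cdot\|_0$, and
\begin{equation}\label{e:W}
\W=-4\operatorname{Area}(T^2)\lim_{a\to\infty}ab .
\end{equation}
\end{lemma}

\begin{proof}
Let $P_\kappa$ be the set where $a-\kappa$ and $\bar b$ lie within $\epsilon$ of the Voronoi cell of $0\in\Lambda$. These sets cover $X$. Write
\[
D_{a,b}=e^{-az-b\bar z}De^{az+b\bar z}=\Delta+Q .
\]
Here $Q$ is the off--diagonal part, and $\Delta$ multiplies $(\chi_\mu,0)$ by $b-\bar\mu$ and $(0,\chi_\mu)$ by $a+\mu$. Let $\Pi$ be the Fourier projection onto the span of $v_1=(1,0)$ and $v_2=(0,\chi_{-\kappa})$, and let $G=\Delta^{-1}(1-\Pi)$.

On $P_\kappa$ the entries of $G$ are $O((1+|\mu|)^{-1})$ in the first component and $O((1+|\mu'+\kappa|)^{-1})$ in the second. Since
\[
1+|\kappa|\le(1+|\mu|)(1+|\mu-\mu'|)(1+|\mu'+\kappa|)
\]
and $q$ is smooth, both $\|GQG\|_N$ and $\|GQv_1\|_N$ are $O(1/|\kappa|)$ for every $N$. Hence $\tilde v_i=(1+GQ)^{-1}v_i$ exists for large $\kappa$, and $\|\tilde v_1-v_1\|_N=O(1/|\kappa|)$. The kernel of $D_{a,b}$ consists of the $\alpha_1\tilde v_1+\alpha_2\tilde v_2$ with $M\alpha=0$, where $M$ has the columns $\Pi D_{a,b}\tilde v_i$.

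The antilinear map $\phi\mapsto\chi_{-\kappa}\phi j$ sends $v_1,v_2$ to $v_2,-v_1$ and covers $\rho$. Therefore $\|\tilde v_2-v_2\|_0=O(1/|\kappa|)$ and
\[
M=\begin{pmatrix}\eta&c^*\\-c&\xi\end{pmatrix},\qquad \xi=\eta^* .
\]
Up to sign, $c$ is the Fourier coefficient at $-\kappa$ of a function bounded in every $\|\cdot\|_N$. So $c$ is negligible. The second component of $\tilde v_1$ is $-GQv_1+O(|\kappa|^{-2})$, which gives
\[
\eta=b+\langle|q|^2\rangle/a+O(|\kappa|^{-2}).
\]
Rouch\'e's theorem, applied to $\det M=\xi\eta+cc^*$, now yields the graphs $U$ and $\rho U$ and formula \eqref{e:W}. It also shows that the rest of $S(q)$ lies in the bidiscs. On $U$ we have $e=\alpha_1$ and $\alpha_2=c\alpha_1/\xi$, which gives \eqref{e:asym}.

It remains to make $c$ constant on $\{|\xi|,|\eta|<5\epsilon\}$. A bounded holomorphic function $g$ on this bidisc splits as $g(0)+\xi g_1+\eta g_2$, with $g_1,g_2$ depending linearly and boundedly on $g$. By the contraction principle the equation
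\[
c_\kappa+\xi r+\eta s=c-rsc^*
\]
therefore has a solution with a constant $c_\kappa$ and holomorphic $r,s$, all of them negligible. Then
\[
\begin{pmatrix}1&-s^*\\ s&1\end{pmatrix}M\begin{pmatrix}1&-r^*\\ r&1\end{pmatrix}
=\begin{pmatrix}\eta'&\bar c_\kappa\\-c_\kappa&\eta'^*\end{pmatrix},
\]
and $\eta'-\eta$ is negligible. Take $\eta'^*$ and $\eta'$ as the new coordinates. The curve becomes $\xi\eta=-|c_\kappa|^2$. Applying the inverse of the right factor to $(\alpha_1,\alpha_2)$ gives generators $e_\pm$ with the required properties.

By \eqref{e:split}, $\cE(q)$ equals $\pi_*\cL(q)$ on these handles. Equality also holds at smooth points of $S(q)$, so the colength is finite. Finally $j^2=-1$ excludes fixed points of $\rho$ on $\Sigma$, so the real points of $S(q)$ are isolated.
\end{proof}

Every component of $S(q)$ contains $U$ or $\rho U$, where $\det M$ vanishes to first order. So the local determinants of the appendix are reduced everywhere. By \eqref{e:fiber}, the solutions with monodromy $h$ form the dual space of the fiber $\cE(q)/\m_h\cE(q)$.

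\section{The inverse transformation}

We now start from arbitrary spectral data and construct a potential. For $z\in\C$ and $k\in\Z$, let $E_k(z)$ be the space of global sections of $\cE$ which are
\[
O(|u|^k)\,e^{az+b\bar z}e\quad\text{on }U,\qquad O(|u|^k)\,e^{az+b\bar z}je\quad\text{on }\rho U .
\]
On $U$ we use the branch of $(a,b)$ with $b$ small, and on $\rho U$ the branch with $a$ small. The space $E_k(z)$ is $j$--invariant, and $E_k(z+\gamma)=h_\gamma E_k(z)$ for $\gamma\in\Gamma$.

\subsection{Capping the handles}
Choose a large closed curve $C\subset U$ around the origin which avoids the handles. Together with $\rho C$ it bounds a compact part of $\Sigma$, the \emph{core}. From each handle outside the core remove the set $\{|\xi|,|\eta|\le\epsilon\}$, and glue in the two \emph{caps} $\{|\xi|<3\epsilon\}$ and $\{|\eta|<3\epsilon\}$. Extend $\cL$ over the caps by means of the frames $e_+$ and $e_-$. Let $\vartheta$ be a smooth radial function which is $0$ for $|\xi|\le2\epsilon$ and $1$ for $|\xi|\ge5\epsilon/2$.

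Extend the function $a$ from $U$ to the caps by $a(\xi,-\vartheta t_\kappa/\xi)$. This identifies the capped sheet with a neighborhood of infinity in $\C$. The Beltrami coefficient of this identification is negligible, together with all its derivatives. Hence the complex structure extends smoothly over a point $\infty$, with a holomorphic coordinate asymptotic to $1/a$. In the same way $\rho U$ is completed by a point $o$, and we obtain a compact Riemann surface $\Sigma^\circ$. Interpolating between $e$ and the $e_+$ gives a smooth frame whose $\dbar$ is negligible. With it, the bundle extends to a holomorphic line bundle $\cL^\circ$ on $\Sigma^\circ$.

The \emph{inner discs} are the discs of radius $2\epsilon$ in the caps, together with small discs around the points of the core at which $\cE\ne\pi_*\cL$. Let $\mathcal X_k$ be the space of $W^{1,4}$--sections of $\cL^\circ(ko+k\infty)$ which are holomorphic on the inner discs and have their germs in $\cE$ at those points. Let $\mathcal Y_k$ be the space of $L^4$--forms of type $(0,1)$, with values in the same bundle, which vanish on the inner discs. We define the \emph{index} of the data as
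\[
\iota=\deg\cL^\circ+\chi(\cO_{\Sigma^\circ})-\operatorname{colength}\cE-2 .
\]

\begin{lemma}\label{l:fredholm}
There is a smooth family of Fredholm operators $\cD_z\colon\mathcal X_k\to\mathcal Y_k$ of index $\iota+2k+2$ with $\ker\cD_z\cong E_k(z)$. On the interior of the core, away from the inner discs, the elements of the cokernel are holomorphic sections of $K\otimes\cL^{-1}$. They are determined by their restriction to any open set there that meets each component of $\Sigma^\circ$. The index $\iota$ depends only on the isomorphism class of the data.
\end{lemma}

\begin{proof}
Let $\Phi_z$ be equal to $az+b\bar z$ on both sheets beyond $C$ and $\rho C$, cut off to zero in thin collars of these curves. The sections $e_+(z)=e^{az+b\bar z}e_+$ and $e_-(z)=je_+(z)$ satisfy \eqref{e:rel} with $c_\kappa(z)=c_\kappa\chi_{-\kappa}(z)$. Given a section $\sigma$ of $\cE$, write it as $f_+e_+(z)+f_-e_-(z)$ on each handle. Put $\sigma^\circ=e^{-\Phi_z}\sigma$ away from the caps, and
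\[
\sigma^\circ=\Big(f_+(\xi)+\vartheta\,\frac{c_\kappa(z)}{\xi}f_-(-t_\kappa/\xi)\Big)e_+
\]
on the first cap, with the symmetric formula on the second. Then
\begin{equation}\label{e:Dz}
\cD_z\sigma^\circ:=\dbar\sigma^\circ+\sigma^\circ\,\dbar\Phi_z-\cR_z\sigma^\circ=0,\qquad
\cR_z\sigma^\circ=\frac{c_\kappa(z)}{\xi}f_-(-t_\kappa/\xi)\,\dbar\vartheta\;e_+ .
\end{equation}
In the definition of $\cR_z$ we read $f_-$ as the coefficient of $\sigma^\circ$ on the inner disc of the other cap. The formula on the second cap is again symmetric. Conversely, if $\sigma^\circ$ solves \eqref{e:Dz}, then the first formula defines holomorphic functions $f_\pm$ and hence a section $\sigma$.

By Cauchy's estimates, $\sigma\in E_k(z)$ if and only if $\sigma^\circ=O(|u|^k)$. In that case $\cR_z\sigma^\circ$ vanishes to infinite order at $o$ and $\infty$. So $\sigma^\circ$ is a smooth section of $\cL^\circ(ko+k\infty)$ whose Taylor series at these points are holomorphic. This identifies the kernel.

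Since the $c_\kappa$ are negligible, $\cR_z$ is bounded from $C^0$ to $\mathcal Y_k$, and so is each of its $z$--derivatives. Thus $\cD_z$ is a smooth family of compact perturbations of $\dbar\colon\mathcal X_k\to\mathcal Y_k$. By Serre duality $\mathcal Y_k$ maps onto the first cohomology of $\cL^\circ(ko+k\infty)$. The index is therefore given by the Riemann--Roch theorem, less the number of linear conditions that define $\cE$.

An element $\tau$ of the cokernel is an $L^{4/3}$--section on the complement of the inner discs. Test it against sections supported in that complement, on which $\cR_z$ vanishes. This shows that $e^{-\Phi_z}\tau$ is holomorphic, and unique continuation follows.

Allowing a simple pole at a point $x$ of the core raises the index by one. It replaces the cokernel by the subspace of those $\tau$ that vanish at $x$. Hence for $n$ generic poles, with $n$ large, the space that replaces $E_{-1}(z)$ has dimension $\iota+n$. That space depends only on the isomorphism class of the data.
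\end{proof}

\begin{definition}
Spectral data are \emph{non--special} if $\iota=0$ and $E_{-1}(z)=0$ for all $z$.
\end{definition}

\subsection{The Baker--Akhiezer function}
Suppose that the data are non--special. Then $\dim E_0(z)\ge2$ by Lemma~\ref{l:fredholm}, and $\sigma\mapsto(\sigma^\circ(\infty),\sigma^\circ(o))$ is injective on $E_0(z)$. So this map is an isomorphism, and $\cD_z$ is surjective for $k=0$. Let $\psi_1(z)$ be the section with values $(e,0)$, and let $\psi_2(z)=j\psi_1(z)$. These sections depend smoothly on $z$. By \eqref{e:Dz} and elliptic regularity their expansions at $o$ and $\infty$ may be differentiated in $z$.

\begin{lemma}\label{l:BA}
There is a unique smooth periodic function $q$ with $D\psi=0$, and $\psi(z+\gamma)=h_\gamma\psi(z)$. Up to a constant factor of modulus one, $q$ depends only on the isomorphism class of the data.
\end{lemma}

\begin{proof}
On $U$ we have $\psi_2=e^{az+b\bar z}(-q(z)/a+O(|a|^{-2}))e$, which defines $q$. Hence $\partial\psi_2+q\psi_1$ satisfies on $U$ the growth condition for $k=-1$. It does so on $\rho U$ as well, because there $a=O(1/|b|)$ and the leading coefficient of $\psi_2$ is constant. Thus $\partial\psi_2+q\psi_1\in E_{-1}(z)=0$. Applying $j$ gives $\dbar\psi_1=\bar q\psi_2$.

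Uniqueness of $\psi$ gives its monodromy, and so $q$ is periodic. Isomorphic data have the same spaces $E_k(z)$. The two sections $\psi_1$ then differ by the limit $\lambda$ of the ratio of the frames, and the two potentials differ by the factor $\bar\lambda/\lambda$.
\end{proof}

The same expansions show that
\begin{equation}\label{e:E1}
\psi_1,\ \psi_2,\ \partial\psi_1,\ \dbar\psi_2\quad\text{is a basis of }E_1(z).
\end{equation}

\subsection{The Cauchy kernel}
To see that all potentials are obtained in this way, we need the following vanishing theorem.

\begin{lemma}\label{l:cauchy}
The spectral data of every smooth potential $q$ are non--special.
\end{lemma}

\begin{proof}
The residue of $D_{a,b}^{-1}\,da\wedge db$ along $S(q)$ has rank one. After undoing the gauge $e^{az+b\bar z}$, its integral kernel is $\psi(z)\otimes\varphi(z')$. Here $\varphi_1,\varphi_2$ are meromorphic sections of $K\otimes\cL^{-1}$ which solve the transposed equation with monodromy $h^{-1}$. The transposed equation is \eqref{e:D} with $\bar q$ in place of $q$. By \eqref{e:trace},
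\begin{equation}\label{e:norm}
\langle\varphi_1\psi_1\rangle=-da,\qquad\langle\varphi_2\psi_2\rangle=db .
\end{equation}
Together with \eqref{e:asym} for $q$ and for $\bar q$, this gives $\varphi=e^{-az-b\bar z}O(1)\,da/e$ on $U$, in the norm $\|\cdot\|_0$. The estimate on $\rho U$ is analogous. If $\sigma$ is a local section of $\cE$, then $\sigma\varphi_i(z')$ is a holomorphic function on $X$ times the form $\varpi$ of the appendix.

For $x,x'\in\Sigma$ the $1$--form
\[
\theta=\varphi_1(z,x')\psi_1(z,x)\,dz-\varphi_2(z,x')\psi_2(z,x)\,d\bar z
\]
is closed. If $h(x)\ne h(x')$, it has a unique primitive $\Omega(z;x,x')$ with monodromy $h(x)/h(x')$. For suitable $\gamma$,
\begin{equation}\label{e:Omega}
\Omega=\Big(\frac{h_\gamma(x)}{h_\gamma(x')}-1\Big)^{-1}\int_z^{z+\gamma}\theta .
\end{equation}
Let $p_1\,dz-p_2\,d\bar z$ and $\omega$ be the periodic factors of $\theta$ and $\Omega$. Then
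\[
(a-a'+\mu)\,\hat\omega(\mu)=\hat p_1(\mu),\qquad(b-b'-\bar\mu)\,\hat\omega(\mu)=-\hat p_2(\mu).
\]
One of the two factors on the left has modulus at least $|u-u'|/2$. Hence
\begin{equation}\label{e:est}
\|\omega\|_0\le\frac{2(\|p_1\|_0+\|p_2\|_0)}{|u-u'|}.
\end{equation}
Taking $\mu=0$ and using \eqref{e:norm}, we also see that $\Omega$ has a simple pole with residue $1$ at $x'=x$, provided that $x$ lies over a smooth point of $S(q)$.

Let $\sigma\in E_{-1}(z)$, fix such a point $x$, and consider $\Omega(z;x,x')\sigma(x')$ as a $1$--form in $x'$. By \eqref{e:Omega} and \eqref{e:res}, its residues over each point other than $h(x)$ sum to zero. Choose closed curves in $U$ with $|a'|=r+O(1)$ and length $O(r)$ which avoid the handles. By \eqref{e:est} the integrals over these curves and over their conjugates are $O(1/r)$. The residue theorem gives $\sigma(x)=0$. Thus $E_{-1}(z)=0$.

Now fix a generic point $x'$ of the core. By \eqref{e:Omega} and \eqref{e:est}, $\Omega(z;\cdot,x')$ is a section of $\cE$ with a simple pole at $x'$ which satisfies the growth condition for $k=-1$. So allowing this pole enlarges the kernel of $\cD_z$ and leaves the cokernel unchanged. Hence all elements of the cokernel vanish at $x'$. As $x'$ is generic, the cokernel is zero and $\iota=0$.
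\end{proof}

\begin{theorem}\label{t:bundles}
The map $q\mapsto(S(q),\cL(q),j,\cE(q),e)$ is a bijection from the smooth periodic potentials, modulo constant factors of modulus one, onto the isomorphism classes of non--special spectral data. Its inverse is given by Lemma~\ref{l:BA}.
\end{theorem}

\begin{proof}
The data of $q$ are non--special by Lemma~\ref{l:cauchy}. By \eqref{e:asym} their Baker--Akhiezer function is the evaluation $\psi$, so Lemma~\ref{l:BA} returns $q$.

Conversely, let non--special data on $S$ produce $q$ and $\psi$. Far out on $U$ and $\rho U$ we have $\psi\ne0$, so these sheets lie in $S(q)$. They must be the two sheets of $S(q)$. Every component of either curve contains one of the sheets, and hence $S=S(q)$.

The family $\psi$ is a section of the kernel bundle tensored with $\cL$. In other words it is a homomorphism $\cL(q)\to\cL$. This homomorphism commutes with $j$ and maps $\cE(q)$ injectively into $\cE$. By \eqref{e:asym}, the ratio of the image of the frame of $\cL(q)$ to the frame of $\cL$ tends to $1$.

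Suppose that some germ of $\cE$ does not lie in $\cE(q)$. Choose the core so large that it contains the point in question, and cut the germ off. Its $\dbar$ can be removed by the invertible operator $\cD_z$ that belongs to $\cE(q)$ and $k=-1$. This produces a non--zero element of the space $E_{-1}(z)$ of $\cE$, a contradiction. So $\cE(q)=\cE$, and therefore $\cL(q)=\cL$.
\end{proof}

\section{Conformal $2$--tori in $S^4$ with prescribed spectrum}

We pass from line bundles to immersions and then decide which curves are spectra.

\subsection{The closing condition}
Let the data be non--special. A $2$--dimensional linear system $H\subset H^0(W)$ is dual to a $j$--invariant quotient $H^*$ of $\cE/\m_{h_0}\cE$ of complex dimension four. The section that belongs to $l\in H$ is $\phi=l\circ\psi$. By the Dirac equation, $\phi$ vanishes to second order at $z$ if and only if $\phi_1$, $\phi_2$, $\partial\phi_1$ and $\dbar\phi_2$ vanish there. In view of \eqref{e:E1}, Theorem~\ref{t:bundles} gives the following classification.

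\begin{theorem}\label{t:tori}
M\"obius classes of conformal immersions $f\colon T^2\to S^4$ with trivial normal bundle correspond bijectively to isomorphism classes of the following objects: one of the chosen representations $h_0$, non--special spectral data, and a $j$--invariant $4$--dimensional quotient $H^*$ of $\cE/\m_{h_0}\cE$ such that $E_1(z)\to H^*$ is an isomorphism for all $z$. The immersion sends $z$ to the quaternionic line in $H$ that annihilates $E_0(z)$.
\end{theorem}

\subsection{Avoiding singular potentials and branch points}
Let $S$ be irreducible and asymptotically free. We take the core so large that $\Sigma^\circ$ is connected. Consider normal data of index zero, and a $\rho$--invariant effective divisor $Z$ of degree four in the core.

Choose a disc $B$ in the interior of the core which is disjoint from $\rho B$ and from $Z$. Let $\mathcal A$ be the real Banach space of $(0,1)$--forms $\alpha$ of class $C^1$ which vanish outside $B\cup\rho B$ and satisfy $\rho^*\alpha=\bar\alpha$. Replacing $\dbar$ by $\dbar+\alpha$ gives new normal data $\cL_\alpha$ of index zero.

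\begin{lemma}\label{l:generic}
For $\alpha$ in a dense subset of $\mathcal A$, the data $\cL_\alpha$ are non--special and, for all $z$, no non--zero section in $E_1(z)$ vanishes on $Z$.
\end{lemma}

\begin{proof}
Each of the two conditions says that a smooth family $\cD_{\alpha,z}$ of operators of index zero is invertible for all $z$. The first family belongs to $\cL_\alpha$ and $k=-1$, the second to $\cL_\alpha(-Z)$ and $k=1$. We treat them together.

Suppose that the kernel at $(\alpha,z)$ has dimension $n>0$. It is $j$--invariant, so $n\ge2$. Let $\sigma_i$ and $\tau_k$ be bases of the kernel and the cokernel. The finite dimensional reduction gives a smooth $n\times n$ matrix function near $(\alpha,z)$ which vanishes exactly where the kernel has dimension $n$. Its derivative in the direction $\dot\alpha$ is
\[
\Big(\int\dot\alpha\wedge\sigma_i\tau_k\Big)_{i,k}.
\]

Since $\Sigma^\circ$ is connected, kernel and cokernel restrict injectively to $B$. We may choose $\sigma_1,\sigma_2$, and also $\tau_1,\tau_2$, with strictly increasing orders of vanishing at the center of $B$. Then the holomorphic forms $\sigma_1\tau_1$, $\sigma_1\tau_2$ and $\sigma_2\tau_2$ are linearly independent on $B$. The complexification of $\mathcal A$ contains all smooth $(0,1)$--forms supported in $B$. So the derivative has real rank at least three.

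Thus the set where the kernel has dimension $n$ lies locally in a submanifold of codimension three of $\mathcal A\times\C$. The projection of such a submanifold to $\mathcal A$ is a Fredholm map of index $-1$. Its image is meagre by the Sard--Smale theorem \cite{Sm}. Countably many of these submanifolds cover all points with non--trivial kernel, and Baire's theorem completes the proof.
\end{proof}

\begin{theorem}\label{t:curves}
An irreducible analytic curve $S'\subset\Hom(\Gamma,\C_*)$ is the spectrum of a smooth conformal immersion $f\colon\C/\Gamma\to S^4$ with trivial normal bundle if and only if
\begin{enumerate}
\item $S=h_0S'$ is asymptotically free for some positive real representation $h_0$, and
\item $S'$ has multiplicity at least four at the trivial representation.
\end{enumerate}
The immersion can be chosen to have normal spectral data. Its Willmore energy is given by \eqref{e:W}.
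\end{theorem}

\begin{proof}
Condition (1) is necessary by Lemma~\ref{l:direct}. Condition (2) is necessary by \eqref{e:fiber}, because $\dim_\C H^0(W)\ge4$.

Assume both conditions. By the last paragraph of the appendix, $\Sigma^\circ$ carries a line bundle $\cL^\circ$ of degree $\operatorname{genus}(\Sigma^\circ)+1$ with a lift $j$ such that $j^2=-1$. Choose a holomorphic frame $e$ on the disc in $\Sigma^\circ$ that is bounded by $C$ and contains $\infty$. Use $e$ and $je$ as $e_+$ and $e_-$, and glue over the handles by \eqref{e:rel} with $c_\kappa=\sqrt{t_\kappa}$. This gives normal data of index zero.

The ideal $\m_{h_0}$ defines a $\rho$--invariant divisor on $\Sigma$ whose degree is the multiplicity of $S$ at $h_0$. Since $\rho$ has no fixed points, this divisor contains a $\rho$--invariant divisor $Z$ of degree four. Choose $\alpha$ as in Lemma~\ref{l:generic}. Then $H^*=\cL_\alpha|_Z$ is a quotient of the fiber at $h_0$ which satisfies the condition of Theorem~\ref{t:tori}. The resulting immersion has spectrum $h_0^{-1}S=S'$.
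\end{proof}

\section{Isospectral tori}

Throughout this section $S$ is irreducible and asymptotically free, with multiplicity exactly four at $h_0$. We denote by $Z$ the divisor defined by $\m_{h_0}$. The asymptotes of a spectrum determine the complex line bundle underlying $W$, so all tori with spectrum $h_0^{-1}S$ can be described with the same $h_0$. We call such a torus \emph{normal} if its data are normal. For a normal torus $H^*=\cL|_Z$ and $H=H^0(W)$. With the simplest singularities there are no other tori.

\begin{lemma}\label{l:normal}
Suppose that $h_0$ is an ordinary fourfold point and that all other singularities of $S$ are ordinary double points at real representations. Then every torus with spectrum $h_0^{-1}S$ is normal.
\end{lemma}

\begin{proof}
At a singular point of multiplicity $m$ we have $\dim\cE/\m\cE\ge m$. At $h_0$ this is the closing condition. At a real double point it holds because the fiber is a non--zero quaternionic vector space.

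Let $l,l'$ be local coordinates on $X$ such that $l$ vanishes to first order on each branch. Then $\dim\cE/l\cE=m$, so $\m\cE=l\cE$, and $\cE$ is stable under $l'/l$. This function takes distinct values on the $m$ branches, so it generates the algebra $\pi_*\cO_\Sigma$ over $\cO_X$. Hence $\cE=\pi_*\cL$.
\end{proof}

\subsection{The real Jacobian}
The quotient $N=\Sigma/\rho$ is a non--orientable surface with one end. Let $\Z_w$ be its orientation system. Let $\mathcal J$ be the group of flat unitary line bundles on $\Sigma$ with a parallel antilinear lift of $\rho$ whose square is $+1$. It is the character group of
\[
H_1(N;\Z_w)\cong H^1_c(N;\Z),
\]
which is free abelian of rank equal to the genus $g\le\infty$ of $\Sigma$. Thus $\mathcal J\cong(S^1)^g$, with the product topology.

Since $H^2(N;\Z_w)=0$, every element of $\mathcal J$ is given by a connection $d+i\theta$, where $\theta$ is closed and $\rho^*\theta=-\theta$. The waist of a handle is homologous to its conjugate, and so is the curve $C$. Therefore $\theta$ has no periods on these curves. The flat bundle thus has a parallel unit frame on $U$ beyond $C$, and this frame extends over each handle. Tensoring spectral data with it twists $\cL^\circ$ by a flat bundle and changes the phases of the $c_\kappa$. So $\mathcal J$ acts on the set $\cP$ of isomorphism classes of normal data of index zero on $S$.

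\begin{lemma}\label{l:jac}
The action of $\mathcal J$ on $\cP$ is free and transitive.
\end{lemma}

\begin{proof}
We first solve the Poisson equation for $\rho$--invariant real functions. On the part $|\xi|,|\eta|<2\epsilon$ of a handle, an invariant harmonic function has the form $F(\xi)+F(\bar\eta)-F(0)$ with $F$ harmonic on the disc. There is no logarithmic term, because $\log|\xi/\eta|$ is odd under $\rho$. For a function $\phi$ of this kind put
\[
\phi^\circ=\phi-(1-\vartheta)\big(F(-t_\kappa/\bar\xi)-F(0)\big)
\]
on the first cap, and symmetrically on the second.

As in Lemma~\ref{l:fredholm}, the Laplacian of $\Sigma$ becomes a compact perturbation of the Laplacian of $\Sigma^\circ$. It maps invariant $W^{2,4}$--functions that are harmonic on the inner discs to invariant $L^4$--densities that vanish on them, and it has index zero. Its kernel consists of the bounded invariant harmonic functions on $\Sigma$. These have a limit at infinity, so they are constant by the maximum principle. The perturbation produces only densities of integral zero, again because there is no logarithmic term. Hence the image consists of all densities of integral zero.

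Suppose that an element of $\mathcal J$ fixes a point of $\cP$. Then it has a real holomorphic section $s$ without zeros such that $\log|s|$ is bounded on the sheets, and so also on the handles. This invariant harmonic function is constant. Therefore $s$ is parallel and the element is trivial.

For transitivity let $\cL,\cL'\in\cP$. The bundle $\cN=\cL'\otimes\cL^{-1}$ has a real structure, which we also call $j$, and the frame $n=e'/e$ on $U$. On a handle with $t_\kappa>0$ the frame $n_+=e_+'/e_+$ satisfies $jn_+=wn_+$, where $w$ is a constant multiple of $\xi/\xi'$ and $ww^*=1$. Laurent expansion gives
\[
\log w=i\beta+v(\xi)-v^*(\eta),\qquad\beta\in\R,\quad v(0)=0,
\]
with $v$ bounded independently of $\kappa$. So $n_\kappa=e^{i\beta/2-v^*(\eta)}n_+$ is a real frame on the handle. On $Y_\kappa\cap U$ it equals $e^{i\beta/2}n$ up to a negligible relative error. If $t_\kappa=0$, we let $n_\kappa$ be $n_+$ on one disc and $jn_+$ on the other.

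With these frames $\cN$ can be capped. The capped bundle has degree zero, because the indices of $\cL$ and $\cL'$ agree. Choose an invariant metric on $\cN$ with $|n_\kappa|=1$ on the inner parts of the handles and $|n|=1$ on the sheet outside the handles, interpolating by $\vartheta$. Its curvature is negligible and has integral zero. By the first part of the proof, a bounded conformal factor makes the metric flat. With the flat metric $\cN$ is an element of $\mathcal J$ which takes $\cL$ to $\cL'$.
\end{proof}

We give $\cP$ the topology of $\mathcal J$ and write the action additively. The solution of the Poisson equation depends continuously on its right hand side. In particular $\alpha\mapsto\cL_\alpha$ is a continuous map $\mathcal A\to\cP$.

\subsection{Darboux transforms as translations}
For $x\in\Sigma$ and $\cL\in\cP$, let $\cL^x$ be the bundle $\cL(-x-\rho x)$ with the frame $ae$. On the handles we multiply $e_+$ by $m(\xi)m^*(\eta)/\overline{m(0)}$, where $m(\xi)=a(\xi,0)$. This preserves the form of \eqref{e:rel}. The capped bundle is $\cL^\circ(o+\infty-x-\rho x)$, so the index is again zero. Hence $\cL^x=\cL+A(x)$ for a continuous map $A\colon N\to\mathcal J$ which does not depend on $\cL$.

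\begin{lemma}\label{l:darboux}
Let $f$ be a normal torus with data $\cL$, and let $f^x$ be the Darboux transform defined by $\psi(\cdot,x)$. If $\psi(\cdot,x)$ has no zeros and $f^x$ is immersed, then $f^x$ is the normal torus with data $\cL+A(x)$.
\end{lemma}

\begin{proof}
Let $\Psi$ be the matrix with the columns $\psi(\cdot,x)$ and $\psi(\cdot,x)j$. It is invertible. The space $E_{-1}(z)$ of $\cL^x$ consists of the combinations of $\psi_1(z)$ and $\psi_2(z)$ which vanish at $x$ and $\rho x$. So $\cL^x$ is non--special.

The holomorphic line bundle of $f^x$ is $(KW,d^\nabla)$, where $\nabla=d-d\Psi\,\Psi^{-1}$; see the proof of \cite[Lemma 2.10]{BLPP}. In the trivialization $(\phi_1\,dz,\phi_2\,d\bar z)$ the operator $d^\nabla$ again has the form \eqref{e:D}. Since $\nabla$ is flat, this operator annihilates $\nabla\psi$. The two components of $\nabla\psi$ are $\partial\psi_1$ and $\dbar\psi_2$ plus combinations of $\psi_1$ and $\psi_2$, and they vanish at $x$ and $\rho x$. They therefore form the Baker--Akhiezer function of $\cL^x$. The claim follows from Theorem~\ref{t:bundles}.
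\end{proof}

\begin{lemma}\label{l:dense}
The finite sums of the $A(x)$ with $x\notin Z$ are dense in $\mathcal J$.
\end{lemma}

\begin{proof}
A closed subsemigroup of a compact group is a group. So it suffices to show that no character $0\ne\gamma\in H_1(N;\Z_w)$ is trivial on all of these $A(x)$.

The flat bundle $A(x)$ has a real meromorphic section with simple poles at $x$ and $\rho x$. The logarithm $G_x$ of its norm is harmonic elsewhere, and the holonomy along $\gamma$ is $\exp(\pm i\int_\gamma *dG_x)$. The integral is continuous in $x$, except for a jump by $\pm2\pi$ when $x$ crosses $\gamma$. As $x$ runs through a loop $\delta$ in $N$, the holonomy therefore winds $\pm\gamma\cdot\delta$ times around the circle. Since $N$ has one end, $H^1_c(N;\Z)\to H^1(N;\Z)$ is injective. So $\gamma\cdot\delta\ne0$ for some loop $\delta$, which we may take to avoid $Z$.
\end{proof}

\subsection{Conformal tori with $\W<8\pi$}
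We use two results of \cite[Lemmas 2.1, 2.7 and 2.11]{BLPP}. Let $f$ be a conformal torus with $\W(f)<8\pi$. First, $H^0(W)$ has quaternionic dimension two. Second, every non--zero holomorphic section with non--trivial monodromy is nowhere zero, and its Darboux transform is a conformal embedding with the same energy.

By the first result and Theorem~\ref{t:curves}, an irreducible spectrum with $\W<8\pi$ automatically has multiplicity exactly four at the trivial representation. We can now describe the level sets.

\begin{theorem}\label{t:iso}
Let $S$ be an irreducible asymptotically free curve with multiplicity four at a positive real representation $h_0$, and let $g\le\infty$ be the genus of its normalization.
\begin{enumerate}
\item The M\"obius classes of normal conformal immersions with spectrum $h_0^{-1}S$ correspond bijectively to an open dense subset $\cP_0$ of the torus $\cP\cong(S^1)^g$. The immersion depends continuously, in the $C^\infty$--topology, on the point of $\cP_0$.
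\item The Darboux transformation at $x\in\Sigma$ acts as the translation by $A(x)$ whenever it yields a non--singular immersed transform. These translations generate a dense subgroup.
\item If $\W<8\pi$, then $\cP_0=\cP$. Up to M\"obius transformations, each of these tori is a $C^\infty$--limit of iterated Darboux transforms of any other.
\end{enumerate}
If the singularities of $S$ are as in Lemma~\ref{l:normal}, then every conformal immersion with this spectrum is normal.
\end{theorem}

\begin{proof}
Let $\cP_0$ be the set of data that satisfy both conditions of Lemma~\ref{l:generic}. The bijection is Theorem~\ref{t:tori}, and $\cP_0$ is dense by Lemma~\ref{l:generic}.

An element of $\mathcal J$ changes the operators $\cD_z$ through finitely many parameters on the core and through the phases of the $c_\kappa$. Since the $c_\kappa$ are negligible, the operators and all their $z$--derivatives are norm continuous for the product topology. As $T^2$ is compact, $\cP_0$ is open. The Baker--Akhiezer function, and with it the immersion, is continuous on $\cP_0$. This proves (1). Statement (2) is Lemmas~\ref{l:darboux} and~\ref{l:dense}.

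Let $\W<8\pi$. By \eqref{e:W} all tori in $\cP_0$ have this energy. For $x\notin Z$ the section $\psi(\cdot,x)$ is non--zero and has non--trivial monodromy as a section of $W$. The results quoted above and Lemma~\ref{l:darboux} give
\[
\cP_0+A(x)\subset\cP_0\qquad\text{for all }x\notin Z .
\]
Now let $\cL\in\cP$ be arbitrary. Since $\cP_0$ is open and not empty, Lemma~\ref{l:dense} provides points $x_1,\dots,x_n\notin Z$ with $\cL-\sum A(x_i)\in\cP_0$. Adding the $A(x_i)$ one at a time, we conclude that $\cL\in\cP_0$. Thus $\cP_0=\cP$. By Lemma~\ref{l:dense} the iterated Darboux transforms of any point are dense in $\cP$, and continuity gives (3).
\end{proof}

\appendix
\section{}

We collect the standard facts used above. Let $D_{a,b}$ have a kernel of dimension $n$ at a point $h\in X$. Split off its kernel and cokernel at $h$, and write the family in block form $(D_{ik})$, with $D_{11}$ invertible near $h$. Put
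\[
\tilde V=\begin{pmatrix}1\\-D_{11}^{-1}D_{10}\end{pmatrix},\qquad
\tilde W=\begin{pmatrix}1&-D_{01}D_{11}^{-1}\end{pmatrix},\qquad
M=\tilde WD_{a,b}\tilde V .
\]
Then $M$ is a holomorphic $n\times n$ matrix which vanishes at $h$. We have $\ker D_{a,b}=\tilde V\ker M$, and $D_{a,b}^{-1}-\tilde VM^{-1}\tilde W$ is holomorphic. Up to a unit, $\det M$ does not depend on the splitting.

Suppose that $\det M$ is reduced. The module $\cE(q)$ is generated by the $n$ coordinates on $\ker M$. If a vector $g$ of holomorphic functions is a relation among them, then $(M^t)^{-1}g$ is holomorphic at the smooth points of the curve, and hence everywhere by Hartogs' theorem. So $\cE(q)\cong\cO_X^n/M^t\cO_X^n$. In particular
\begin{equation}\label{e:fiber}
\big(\cE(q)/\m_h\cE(q)\big)^*\cong\ker D_h,\qquad \operatorname{mult}_hS(q)\ge\dim\ker D_h .
\end{equation}

The Poincar\'e residue of $da\wedge db/\det M$ is
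\[
\varpi=\frac{db}{\partial_a\det M}=-\frac{da}{\partial_b\det M}.
\]
It generates the dualizing sheaf of the curve. So for every holomorphic function $g$ on $X$ near $h$,
\begin{equation}\label{e:res}
\sum_{x\in\pi^{-1}(h)}\operatorname{Res}_x g\varpi=0,
\end{equation}
see \cite[Chapter IV]{Se}. The residue of $D_{a,b}^{-1}\,da\wedge db$ is $\tilde V\adj(M)\tilde W\varpi$. Along the curve $M\adj M=\adj(M)M=0$, and therefore
\begin{equation}\label{e:trace}
\tr\big(\partial_aD_{a,b}\,\tilde V\adj(M)\tilde W\big)=\tr\big(\adj(M)\,\partial_aM\big)=\partial_a\det M .
\end{equation}
The same holds with $b$ in place of $a$. The operators $\partial_bD_{a,b}$ and $\partial_aD_{a,b}$ are the projections onto the first and second component, so this gives \eqref{e:norm}.

Finally, consider a compact connected Riemann surface of genus $g$ with an antiholomorphic involution without fixed points. In every degree congruent to $g-1$ modulo two it carries a holomorphic line bundle with an antilinear lift $j$ of the involution such that $j^2=-1$, see \cite[Section 2]{GH}.

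\end{document}
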